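\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor={blue},citecolor={red}]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Rigid rotation is the only stable columnar vortex}
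\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth columnar vortex with bounded derivatives, other than a rigid rotation, is nonlinearly unstable for the 3D incompressible Euler equations. For an open dense set of small, regular and localized perturbations, either the solution blows up or the enstrophy of the perturbation grows at a polynomial rate. This includes the spectrally stable Lamb-Oseen vortex. Combined with the theorem of Ren and Tian \cite{RT}, it classifies the columnar vortices that are stable under localized perturbations. The same instability holds for all nonconstant bounded shear flows and all bounded analytic planar steady flows with a closed streamline.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the incompressible Euler equations in $\R^3$,
\begin{equation}\label{eq:E}
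\partial_t V+V\cdot\nabla V+\nabla \Pi=0,\qquad \nabla\cdot V=0 .
\end{equation}
We write $x=(y,z)\in\R^2\times\R$ and $r=|y|$. By a \emph{planar steady flow} we mean a smooth stationary solution $U=(U_1(y),U_2(y),0)$ whose derivatives of every positive order are bounded. Its vorticity is denoted by $\varpi(y)e_3$. The basic examples are the \emph{columnar vortices} $U_f=f(r)e_\theta$. For $V=U+u$, the perturbation solves
\begin{equation}\label{eq:P}
\partial_t u+U\cdot\nabla u+u\cdot\nabla U+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0,
\end{equation}
and we put $\omega=\curl u$. The system \eqref{eq:P} is locally well-posed in $H^4$ by the usual energy method. A solution is called global if $u\in C([0,\infty);H^4)$.

When $f(r)=cr$ with $c\ne0$, \eqref{eq:P} is the Euler-Coriolis system seen from the inertial frame. Guo, Pausader and Widmayer \cite{GPW} proved that small localized axisymmetric data then give global dispersing solutions, and Ren and Tian \cite{RT} removed the symmetry assumption. The stability or instability of $U_f$ for other profiles is stated as an open problem in \cite[Section 1, remark (4)]{RT}, following \cite{GPW}. Here we solve this problem for general three-dimensional perturbations: no other profile is stable.

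Let $\X$ be the Banach space of divergence free fields with finite norm
\[
\|u_0\|_{\X}=\|u_0\|_{H^4}+\int_\R\sup_{y\in\R^2}|\curl u_0(y,z)|\,dz .
\]
It contains the data considered in \cite{RT}.

\begin{theorem}\label{thm:main}
Let $U=U_f$, where $f(r)/r$ is not constant. There exist $\varepsilon_0>0$ and an open dense subset $\cO$ of the ball $\{\|u_0\|_\X<\varepsilon_0\}$ with the following property. For every $u_0\in\cO$, either the solution of \eqref{eq:P} blows up in finite time, or there is $c>0$ such that
\begin{equation}\label{eq:growth}
\sup_{0\le t\le T}\|\omega(t)\|_{L^2}\ge c\,T^{1/10},\qquad \sup_{0\le t\le T}\|u(t)\|_{H^1}\ge c\,T^{1/4}
\end{equation}
for all large $T$. Moreover, for every $u_0$ in the ball, including $u_0=0$, there is a sequence $v_j\to0$ in $C_c^\infty(\R^3)$ with $u_0+v_j\in\cO$.
\end{theorem}

Call $U$ \emph{stable} if, for every ball of $\R^3$, all divergence free data supported in that ball and sufficiently close to $0$ in $C^\infty$ give global solutions that are bounded in $H^1$. By \cite[Theorem 1.1 and Proposition 2.1]{RT}, such data near a nonzero rigid rotation give global solutions whose Littlewood-Paley pieces of frequency $2^k\ge1$ are $O(2^{-20k})$ in $L^2$, uniformly in time. Their energy is conserved, so they are bounded in $H^1$. Hence we obtain the following classification.

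\begin{corollary}\label{cor:class}
A nonzero columnar vortex is stable if and only if it is a rigid rotation.
\end{corollary}

The instability does not depend on circular symmetry.

\begin{theorem}\label{thm:general}
The conclusions of Theorem \ref{thm:main} hold for a planar steady flow $U$ in each of the following cases.
\begin{enumerate}[(a)]
\item $U$ has a closed streamline on which $\varpi\neq0$, $\nabla\varpi\ne0$, and the period of revolution has nonzero transversal derivative. This holds whenever $U$ is bounded, real analytic and has a closed streamline.
\item $U=(f(y_2),0,0)$, where $f$ is bounded and not constant.
\end{enumerate}
\end{theorem}

For the classical monotone vortices we also prove growth of the energy or of the vorticity maximum.

\begin{theorem}\label{thm:sup}
Let $U=U_f$ with $0<\varpi\in L^1(\R^2)$ and $\varpi'(r)<0$ for $r>0$. For every global solution with $u_0\in\cO$, there is $c>0$ such that, for all large $T$,
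\begin{equation}\label{eq:sup}
\Big(1+\sup_{0\le t\le T}\|u(t)\|_{L^2}\Big)^2\Big(1+\sup_{0\le t\le T}\|\omega(t)\|_{L^\infty}\Big)^3\ge \frac{c\,T}{\log T}.
\end{equation}
\end{theorem}

Several comments place these results in context.

\begin{enumerate}[(1)]
\item The set $\cO$ is defined by a condition on one initial vortex line, see \eqref{eq:O}. It is easy to check. For the Lamb-Oseen vortex $\varpi=2e^{-r^2}$, let $v\in C_c^\infty$ be any divergence free field such that $\int_\R v_3\,dz$ is not a radial function of $y$. Then, for all small $\varepsilon\ne0$, the solution with data $\varepsilon v$ either blows up or satisfies \eqref{eq:growth} and \eqref{eq:sup}. See Remark \ref{rem:explicit}.

\item The stability theory of columnar vortices starts with Kelvin \cite{Ke}. Gallay and Smets \cite{GS1,GS2} proved spectral stability, and subexponential bounds for the linearized group, for a class containing the Lamb-Oseen and Kaufmann-Scully vortices. Albritton and O\.za\'nski \cite{AO} derived nonlinear instability from growing modes of columns with axial flow. Theorem \ref{thm:main} needs no growing mode, and its proof uses no spectral information.

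\item Miao, Ren and Zhang \cite{MRZ} proved linear decay at the rate $t^{-1}$ for axisymmetric perturbations of a family of non-uniform rotations. Theorem \ref{thm:main} shows that the passage from \cite{GPW} to \cite{RT} has no counterpart for non-uniform rotation. It says nothing about the axisymmetric problem itself. Indeed, $rV_\theta$ is constant along the vortex lines of an axisymmetric flow, so $\cO$ contains no axisymmetric data.

\item Vorticity growth under $z$-independent perturbations is classical \cite{Yu,BT}. Those perturbations have infinite energy in $\R^3$, and they destabilize rigid rotation too. A localized perturbation can instead disperse along the axis, and the difficulty is to show that this does not save the vortex. For parallel flows, algebraic growth of localized disturbances was found at the linear level by Landahl \cite{La}.

\item In two dimensions, small scale creation is known for open or generic sets of data \cite{DEJ,JYZ,AS}. In particular, Drivas, Elgindi and Jeong \cite{DEJ} showed that differential rotation is a robust source of growth, which is also the theme here. In $\R^3$, unbounded growth has been proved under symmetry and sign conditions \cite{CJ,EY}, and recent preprints construct particular smooth data that blow up in $\R^3$ or on the torus \cite{OAI,Zh,ABC}. The growth proved here holds on an open dense set near a prescribed equilibrium, with no boundary and no symmetry of the data.

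\item We do not decide whether the solutions with data in $\cO$ blow up, and we do not prove instability in the energy norm alone. The exponents in \eqref{eq:growth} and \eqref{eq:sup} are not expected to be optimal.
\end{enumerate}

The proofs rest on the following ideas.

\begin{itemize}
\item \emph{Vortex lines with mismatched ends.}

A generic perturbation creates a vortex tube which comes from $z=-\infty$ over one streamline of $U$ and leaves towards $z=+\infty$ over another. The two ends turn at different rates. The tube therefore winds around a second, inner tube a number of times proportional to $t$. We measure this by the mutual helicity of the two tubes in the winding gauge, a notion from magnetohydrodynamics due to Berger \cite{Be} and Prior and Yeates \cite{PY}. For a rigid rotation the two rates agree.

\item \emph{A quadratic bound on leakage.}

The winding costs little enstrophy if it spreads over a length $T^2$ by time $T$. The direct bound on the motion of particles across streamlines is linear in $u$, and it allows exactly this length. We use the gradient of the background vorticity to replace it by a quadratic bound (Lemma \ref{lem:leak-id}). For solutions bounded in $H^1$, this confines the winding to a length of order $T$.

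\item \emph{Averaging on an intermediate scale.}

Since $\nabla u$ is only controlled in $L^2$, the tubes may fold and their cross sections may be very large. We average over a vertical scale that is long enough to control the volume of the tubes, but short enough that their flux densities vary little in a weak norm.

\item \emph{A virial identity for helicity.}

For Theorem \ref{thm:sup} the vorticity is not small on average. We test the local conservation law of helicity \cite{Mo} against the vertical displacement of particles. A convexity argument in the spirit of Arnold \cite{Ar} then keeps most particles near their initial streamlines.
\end{itemize}

\subsection{Organization of the article}

Section \ref{sec:overview} constructs the vortex tubes and reduces Theorems \ref{thm:main} and \ref{thm:general} to Proposition \ref{prop:key}. Section \ref{sec:structure} contains two exact identities. The averaged estimates are proved in Section \ref{sec:average}, and Proposition \ref{prop:key} in Section \ref{sec:winding}. Theorem \ref{thm:sup} is proved in Section \ref{sec:monotone}. The density of $\cO$ is shown in the Appendix.

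\section{Overview of the proof}\label{sec:overview}

\paragraph{Notation.} The subscript $h$ denotes the horizontal part of a vector, and $(y_1,y_2)^\perp=(-y_2,y_1)$. The total vorticity is $W=\varpi e_3+\omega$, with initial value $W_0=\varpi e_3+\omega_0$. Implicit constants may depend on $U$ and $u_0$, but not on $T$ or on the large parameter $A$ introduced below.

Let $X(t,\alpha)$ be the flow of $V$. It preserves volume, and Cauchy's formula reads
\begin{equation}\label{eq:cauchy}
W(t,X(t,\alpha))=W_0(\alpha)\cdot\nabla_\alpha X(t,\alpha).
\end{equation}
We write $s(t,x)$ for the initial height of the particle located at $x$ at time $t$, and $\sigma=z-s$ for its vertical displacement. Since $(\partial_t+V\cdot\nabla)\sigma=u_3$,
\begin{equation}\label{eq:sigma}
\|\sigma(t)\|_{L^q}\le\int_0^t\|u(t')\|_{L^q}\,dt',\qquad 2\le q\le\infty .
\end{equation}

\subsection{Twisting bands}

\begin{lemma}\label{lem:a}
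A streamline as in Theorem \ref{thm:general}(a) exists if $U=U_f$ with $f(r)/r$ not constant. It also exists if $U$ is bounded, real analytic and has a closed streamline.
\end{lemma}

\begin{proof}
Let $\Omega=f/r$, so that $\varpi=2\Omega+r\Omega'$. If $\varpi$ were constant, regularity on the axis would give $\Omega=\varpi/2$. Hence $\varpi'\ne0$ on some interval, and $\Omega$ is not constant on any subinterval of it. On a suitable subinterval, none of $\varpi,\varpi',\Omega,\Omega'$ vanishes.

In the analytic case $\varpi$ is not constant, since otherwise $U$ would be bounded and harmonic, hence constant. So $\varpi$ and $\nabla\varpi$ are nonzero on a dense open set, which is invariant under the flow $\Phi_t$ of $U$. The closed streamline lies in a band of closed streamlines, and it suffices to show that the period is not constant on this band. If it had a constant value $\tau$, then $\Phi_\tau$ would be the identity of $\R^2$ by analyticity. The map $\tau^{-1}\int_0^\tau\Phi_t\,dt$ is at bounded distance from the identity, so it is onto. It would also be constant along streamlines, so its Jacobian would vanish identically. This contradicts Sard's theorem.
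\end{proof}

Thus Theorem \ref{thm:main} is contained in Theorem \ref{thm:general}. We now fix a band $\{|I|\le1\}\subset\R^2$ with smooth coordinates $(I,\theta)$ in which
\begin{equation}\label{eq:band}
U\cdot\nabla I=0,\quad U\cdot\nabla\theta=\Omega(I),\quad \varpi=\varpi(I)>0,\quad \varpi'(I)\ne0,\quad \Omega'(I)\ne0 .
\end{equation}
The sign of $\varpi$ is arranged beforehand by a reflection. In case (a), the band is a thin annulus around the given streamline. The coordinate $I$ is an affine function of $\varpi$ which increases outwards, and $\theta\in\R/2\pi\mathbb Z$ is the angle variable, oriented counterclockwise. In case (b), the band is a strip on which $f'f''\ne0$, $I$ is an affine function of $y_2$, and $\theta=y_1$.

\subsection{The unstable set and the vortex tubes}\label{sec:tubes}

If $\|u_0\|_\X<\varepsilon_0$ with $\varepsilon_0$ small, then $W_{0,3}\gtrsim1$ over the band. There the initial vortex lines solve
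\begin{equation}\label{eq:ode}
\frac{dy}{dz}=\frac{\omega_{0,h}(y,z)}{\varpi(y)+\omega_{0,3}(y,z)} .
\end{equation}
The right side is bounded by $C\sup_y|\omega_0(y,z)|$, whose integral in $z$ is at most $C\varepsilon_0$. We fix $\varepsilon_0$ so that the vortex line through any point $x$ with $|I|\le\frac34$ is a graph over $z\in\R$, along which $I$ varies by at most $\frac1{100}$. Along this line, $I$ has limits $I_\pm(x)$ as $z\to\pm\infty$, with
\begin{equation}\label{eq:tail}
|I(y(z))-I_\pm(x)|\le C\int_{\pm z'\ge|z|}\sup_y|\omega_0(y,z')|\,dz',\qquad \pm z>0 .
\end{equation}
We define
\begin{equation}\label{eq:O}
\cO=\big\{\|u_0\|_\X<\varepsilon_0:\ I_+(x)\ne I_-(x)\text{ for some $x$ with } 0<I(x)<\tfrac12\big\}.
\end{equation}
By \eqref{eq:tail} and continuous dependence for \eqref{eq:ode}, $I_\pm$ are continuous in $(x,u_0)$. Hence $\cO$ is open. The next lemma is proved in the Appendix.

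\begin{lemma}\label{lem:dense}
If $\|u_0\|_\X<\varepsilon_0$, there are divergence free $v_j\to0$ in $C_c^\infty(\R^3)$ with $u_0+v_j\in\cO$.
\end{lemma}

\begin{remark}\label{rem:explicit}
For $u_0=\varepsilon v$ with $v\in C_c^\infty$, \eqref{eq:ode} gives
\[
I_+-I_-=-\frac{\varepsilon}{\varpi}\,\nabla I\cdot\nabla^\perp\!\int_\R v_3\,dz+O(\varepsilon^2).
\]
So $\varepsilon v\in\cO$ for small $\varepsilon\neq0$ if $\int v_3\,dz$ is not constant on the streamline $I=\frac14$. Under the hypotheses of Theorem \ref{thm:sup}, the band can be chosen so that this is any given circle $r=r_0>0$.
\end{remark}

From now on $u$ is a global solution with $u_0\in\cO$, and $x_*$ is a point as in \eqref{eq:O}. Set
\[
\Omega_\pm=\Omega(I_\pm(x_*)),\qquad d_0=\tfrac14|\Omega_+-\Omega_-|>0 .
\]
Choose cutoffs $\chi_\pm\in C_c^\infty((-\frac14,\frac34))$ and $\wt\chi\in C_c^\infty((-\frac34,-\frac14))$, with values in $[0,1]$, such that $\chi_\pm=1$ near $I_\pm(x_*)$, $\wt\chi=1$ on $[-0.6,-0.4]$, and
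\begin{equation}\label{eq:osc}
|\Omega-\Omega_\pm|\le d_0\quad\text{on }\supp\chi_\pm .
\end{equation}
We regard them as functions of $y$ through $I$, extended by zero outside the band.

In the plane $z=0$, take a bump function with values in $[0,1]$, supported in a small disc around the vortex line of $x_*$. Extend it to be constant along the vortex lines through this disc, and zero elsewhere. This defines $\rho_0\in C^1(\R^3)$ with $W_0\cdot\nabla\rho_0=0$. Define $\wt\rho_0$ in the same way around a point with $I=-\frac12$. If the discs are small, then $\rho_0\wt\rho_0=0$, and by \eqref{eq:tail} there is $z_0$ such that
\begin{equation}\label{eq:ends}
\chi_\pm=1\ \text{ on }\supp\rho_0\cap\{\pm z\ge z_0\},\qquad \wt\chi=1\ \text{ on }\supp\wt\rho_0 .
\end{equation}
Let $\rho,\wt\rho$ be transported by $V$ from these data. On bounded time intervals they vanish for large $|y|$, uniformly in $z$. By \eqref{eq:cauchy}, $W\cdot\nabla\rho=W\cdot\nabla\wt\rho=0$.

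\subsection{Winding density and winding flux}

Define
\begin{equation}\label{eq:BJ}
B=\rho W,\qquad b=B_3,\qquad j=u_hb-u_3B_h,\qquad J=U_hb+j,\qquad a=K*_yb,
\end{equation}
where $K(y)=y^\perp/(2\pi|y|^2)$. Note that $B_h=\rho\omega_h$ and $|j|\le|u||B|$. Tildes denote the same objects for $\wt\rho$. By \eqref{eq:slice} below, the fluxes $\Gamma=\int b\,dy$ and $\wt\Gamma=\int\wt b\,dy$ are independent of $(t,z)$. They are positive. In case (a), we set
\[
\cK(t,z)=\int_{\R^2}(\wt a\cdot B_h+a\cdot\wt B_h)\,dy,\quad
\cF(t,z)=\int_{\R^2}(\wt a\cdot J+a\cdot\wt J)\,dy,\quad \Gamma_*=\frac{\Gamma\wt\Gamma}{2\pi}.
\]
In case (b), the second tube is not needed, and we set
\[
\cK(t,z)=\int_{\R^2}B_1\,dy,\qquad \cF(t,z)=\int_{\R^2}J_1\,dy,\qquad \Gamma_*=\Gamma .
\]
In both cases $\partial_t\cK=\partial_z\cF$, see Lemma \ref{lem:cons}.

\subsection{Choice of scales}

Fix $n\in\{2,6\}$ and $A,T\ge1$. Put
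\[
N=1+\sup_{0\le t\le T}\big(\|\omega(t)\|_{L^2}+\|u(t)\|_{L^n}\big).
\]
Since $\|u\|_{L^6}\lesssim\|\nabla u\|_{L^2}=\|\omega\|_{L^2}$, the choice $n=6$ corresponds to the first norm in \eqref{eq:growth}, and $n=2$ to the second. We define a long scale $\ell$ and an intermediate scale $\lambda$ by
\begin{equation}\label{eq:scales}
\ell^{\frac12+\frac1n}=ATN^2,\qquad \lambda=\frac{\ell^{1/2}}{AN}=\frac{TN}{\ell^{1/n}} .
\end{equation}
In particular $\ell\ge ATN^2$. Vertical averages on the scale $\lambda$ are denoted by
\[
\av{g}(z)=\frac1\lambda\int_z^{z+\lambda}g(z')\,dz' .
\]
Let $\zeta\in C_c^\infty((-2,2))$ be even, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$. It defines two probability averages,
\[
\E_\pm g=\frac1{T\ell}\int_0^T\int_{\pm z>0}|\zeta'(z/\ell)|\,g(t,z)\,dz\,dt .
\]

\subsection{The key proposition}

\begin{proposition}\label{prop:key}
Suppose that $T\ge\max\{16,2z_0\}$ and $N^4\le T/A$. Then
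\begin{equation}\label{eq:key1}
\sup_{0\le t\le T}\int_{|z|\le2\ell}|\av{\cK}(t,z)|\,dz\lesssim\ell^{1/2}N
\end{equation}
and
\begin{equation}\label{eq:key2}
\big|\E_\pm\av{\cF}-\Gamma_*\Omega_\pm\big|\le\Gamma_*d_0+CA^{-1/3}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general} via Proposition \ref{prop:key}]
In view of Lemmas \ref{lem:a} and \ref{lem:dense}, only \eqref{eq:growth} remains to be shown. Fix $A$ so that the last term of \eqref{eq:key2} is at most $\Gamma_*d_0/2$, and let $T$ be large. If $N^4>T/A$, there is nothing to prove. Otherwise, we test $\partial_t\av\cK=\partial_z\av\cF$ against $\zeta(z/\ell)$ and find
\[
\int_\R\zeta(z/\ell)\av\cK\,dz\,\Big|_{t=0}^{t=T}=T\big(\E_+\av\cF-\E_-\av\cF\big).
\]
By \eqref{eq:key2}, the right side has modulus at least $\Gamma_*d_0T$. So \eqref{eq:key1} gives $T\lesssim\ell^{1/2}N$.

For $n=2$ we have $\ell=ATN^2$, and hence $N\ge cT^{1/4}$. For $n=6$ we have $\ell=(ATN^2)^{3/2}$, and hence $N\ge cT^{1/10}$.
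\end{proof}

\section{Structure of the vorticity equation}\label{sec:structure}

The field $B$ is $C^1$, divergence free, and solves $\partial_tB=\curl(V\times B)$. With $\eta=V_1B_2-V_2B_1$, these equations read
\begin{equation}\label{eq:slice}
\partial_tb+\dv_yJ=0,\qquad \partial_zb+\dv_yB_h=0,\qquad \partial_tB_h-\partial_zJ=-\nabla_y^\perp\eta .
\end{equation}

\subsection{Conservation of winding}

The following identity is the local conservation law for mutual helicity in the winding gauge (cf.\ \cite{Be,PY}). We include the proof.

\begin{lemma}\label{lem:cons}
We have $\partial_t\cK=\partial_z\cF$.
\end{lemma}

\begin{proof}
In case (b), integrate the last equation of \eqref{eq:slice} in $y$.

In case (a), let $\mathbb Q=\nabla\Delta^{-1}\dv$ be the orthogonal projection onto gradients in $L^2(\R^2;\R^2)$. The rotation $\perp$ exchanges gradients and divergence free fields. Hence
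\begin{equation}\label{eq:hodge}
\int\big((\mathbb QF)^\perp\cdot G-(\mathbb QG)^\perp\cdot F\big)\,dy=\int F^\perp\cdot G\,dy .
\end{equation}
By \eqref{eq:slice}, $\partial_ta=-(\mathbb QJ)^\perp$ and $\partial_za=-(\mathbb QB_h)^\perp$. Also $\curl_ya=b$. The terms of $\partial_t\cK-\partial_z\cF$ in which no derivative falls on $a$ or $\wt a$ add up to
\[
-\int(\wt a\cdot\nabla^\perp\eta+a\cdot\nabla^\perp\wt\eta)\,dy=\int(\eta\wt b+\wt\eta b)\,dy .
\]
The other terms add up to
\[
\int\big((\mathbb QB_h)^\perp\cdot\wt J-(\mathbb Q\wt J)^\perp\cdot B_h+(\mathbb Q\wt B_h)^\perp\cdot J-(\mathbb QJ)^\perp\cdot\wt B_h\big)\,dy,
\]
which equals $\int(B_h^\perp\cdot\wt J+\wt B_h^\perp\cdot J)\,dy$ by \eqref{eq:hodge}. Both results vanish because $\rho\wt\rho=0$.
\end{proof}

\subsection{Transport across streamlines}

\begin{lemma}\label{lem:leak-id}
Let $\chi\in C_c^\infty((-1,1))$, $G=1-\chi(I)$ and $g=-\chi'(I)/\varpi'(I)$, with $G=1$ and $g=0$ outside the band. Then
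\begin{equation}\label{eq:leak-id}
\partial_t\!\int\rho\,(G+g\omega_3)\,dy+\partial_z\!\int\rho u_3\,(G-g\varpi)\,dy=\int\rho\,\nabla g\cdot(u_h\omega_3-u_3\omega_h)\,dy .
\end{equation}
The same holds for $\wt\rho$.
\end{lemma}

\begin{proof}
Test the first equation of \eqref{eq:slice} against $g$. Since $U\cdot\nabla g=0$,
\[
\partial_t\int\rho g\,(\varpi+\omega_3)\,dy=\int\rho\varpi\,u_h\cdot\nabla g\,dy+\int\rho\,\nabla g\cdot(u_h\omega_3-u_3\omega_h)\,dy .
\]
Next, test $\partial_t\rho+\dv(\rho V)=0$ against $G-g\varpi$, whose gradient is $-\varpi\nabla g$. This gives
\[
\partial_t\int\rho\,(G-g\varpi)\,dy+\partial_z\int\rho u_3\,(G-g\varpi)\,dy=-\int\rho\varpi\,u_h\cdot\nabla g\,dy .
\]
The linear source terms cancel in the sum.
\end{proof}

\section{Averaged estimates for the tubes}\label{sec:average}

In this section and the next, the hypotheses of Proposition \ref{prop:key} are in force and $0\le t\le T$. By \eqref{eq:scales},
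\begin{equation}\label{eq:lam}
N^2\le(T/A)^{1/2}\le\lambda\le\ell^{1/2}/A\le\ell/4 .
\end{equation}
We introduce the following functions of $(t,z)$:
\[
m=\int(\rho+\wt\rho)\,dy,\qquad M=1+\av m,
\]
\[
H=\big\langle\|\omega\|_{L^2_y}^2\big\rangle^{1/2},\qquad h=\lambda H,\qquad P=\big\langle\|u\|_{L^6_y}^6\big\rangle^{1/6}.
\]

\subsection{Volume and leakage}

\begin{lemma}\label{lem:avg}
We have $H\le\min\{1,h\}$ and
\begin{equation}\label{eq:avg}
\frac1\ell\int_\R h^2\,dz\le A^{-2},\qquad \frac1\ell\int_\R P^6\,dz\lesssim A^{-2},\qquad \frac1\ell\int_{|z|\le4\ell}M^3\,dz\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:lam}, $H^2\le N^2/\lambda\le1$ and $\lambda\ge1$. We also have $\int H^2dz\le N^2$ and $\int P^6dz\lesssim N^6$. The first two bounds in \eqref{eq:avg} follow, because $\lambda^2N^2/\ell=A^{-2}$ and $N^6/\ell\le N^4/(AT)\le A^{-2}$.

For the third, choose $C_0$ with $m(0,\cdot)\le C_0$. The mass of $\rho+\wt\rho$ in the slab $\R^2\times[z,z+\lambda]$ is $\lambda\av m$. The particles of this slab with $|\sigma|\le R$ started in a slab of thickness $\lambda+2R$, so they carry mass at most $C_0(\lambda+2R)$. Suppose $\av m\ge4C_0$ and take $R=\lambda\av m/(8C_0)$. Then at least half of the mass has $|\sigma|>R$. Since $\rho+\wt\rho\le1$, we get
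\[
\lambda^n\av m^{n+1}\lesssim\big\langle\|\sigma\|_{L^n_y}^n\big\rangle\qquad\text{wherever }\av m\ge4C_0 .
\]
By \eqref{eq:sigma} and \eqref{eq:scales}, the integral of the right side in $z$ is at most $(TN)^n=\lambda^n\ell$. As $n+1\ge3$, the claim follows.
\end{proof}

The amount of the tubes that has left the expected streamlines is measured by
\[
\mu_\pm=\Big\langle\int\big((1-\chi_\pm)\rho+(1-\wt\chi)\wt\rho\big)\,dy\Big\rangle\le M .
\]

\begin{lemma}\label{lem:leak}
We have $\E_\pm\mu_\pm\lesssim A^{-1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:avg}, the mass of $\rho$ in $\{|z|\le3\ell\}$ is $O(\ell)$. On this region, H\"older's inequality gives
\[
\int\rho|\omega|\lesssim\ell^{\frac12}N,\qquad \int\rho|u|\lesssim\ell^{1-\frac1n}N,\qquad \int\rho|u||\omega|\lesssim\ell^{\frac12-\frac1n}N^2 .
\]
Take $0\le\psi\in C_c^\infty((\frac12,3))$ with $\psi=1$ on $[\frac34,\frac94]$. Multiply \eqref{eq:leak-id}, with $\chi=\chi_\pm$, by $\psi(\pm z/\ell)$ and integrate in $z$ and in time. By \eqref{eq:ends}, $\rho_0G=0$ on the support of this weight. Therefore
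\begin{align*}
\int_{\R^3}\psi(\pm z/\ell)(1-\chi_\pm)\rho(t)\,dx&\lesssim\ell^{\frac12}N+T\ell^{-\frac1n}N+T\ell^{\frac12-\frac1n}N^2\\
&=\frac{\ell}{A\lambda}+\lambda+\frac\ell A\lesssim\frac\ell A .
\end{align*}
The same argument applies to $\wt\rho$ and $\wt\chi$. Since $\lambda\le\ell/4$, this proves the lemma.
\end{proof}

\subsection{Estimates on one slab}

Fix $(t,z)$. We write $\|\cdot\|_q$ for the $L^q$ norm on $\R^2\times[z,z+\lambda]$ with the measure $dy\,dz'/\lambda$. Averages such as $\av b=\av b(t,y,z)$ are viewed as functions on this slab that do not depend on $z'$. Thus $\|\omega\|_2=H$, $\|u\|_6=P$ and $\|\av b\|_q\le\|b\|_q$.

\begin{lemma}\label{lem:slab}
The following statements hold for both tubes.
\begin{enumerate}[(i)]
\item For $1\le q\le2$, $\|\rho\omega\|_q\le M^{\frac1q-\frac12}H$ and $\|B\|_q\lesssim M^{\frac1q}$.
\item $\|j\|_{3/2}\lesssim M^{1/2}P$ and $\|j\|_1\lesssim M^{5/6}P$.
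\item $b-\av b=\dv_yF$, where $|F|\le\lambda\av{|B_h|}$.
\item $\|\av a\|_3\lesssim M^{5/6}$, $\ \|a-\av a\|_2\le h$, and $\|a-\av a\|_3\lesssim h^{2/3}M^{1/6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (i) and (ii) follow from H\"older's inequality, the bound $\|\rho\|_q\le M^{1/q}$, and $H\le1$. For (iii), integrate $\partial_zb=-\dv_yB_h$ from $z''$ to $z'$ and average in $z''$.

The first bound in (iv) is the Hardy-Littlewood-Sobolev inequality $\|\av a\|_3\lesssim\|\av b\|_{6/5}$. By (iii), $a-\av a=(\mathbb QF)^\perp$. So $\|a-\av a\|_{L^2_y}\le h$ for every $z'$, which gives the second bound. The Gagliardo-Nirenberg inequality in $\R^2$ then yields
\[
\|a-\av a\|_{L^3_y}^3\lesssim h^2\,\|\nabla_y(a-\av a)\|_{L^2_y}=h^2\,\|b-\av b\|_{L^2_y}.
\]
Averaging in $z'$ and using (i) gives the third bound.
\end{proof}

\section{Estimates for the winding}\label{sec:winding}

This section proves Proposition \ref{prop:key}.

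\subsection{The winding density}

In case (a), Lemma \ref{lem:slab} gives
\[
\|\wt a\cdot B_h\|_1\le\|\av{\wt a}\|_3\|B_h\|_{3/2}+\|\wt a-\av{\wt a}\|_2\|B_h\|_2\lesssim(M+h)H,
\]
and likewise for $a\cdot\wt B_h$. In case (b), $\|B_1\|_1\le M^{1/2}H$. So in both cases $|\av\cK|\lesssim(M+h)H$. Now \eqref{eq:key1} follows from the Cauchy-Schwarz inequality, \eqref{eq:avg} and $\int H^2dz\le N^2$.

\subsection{The winding flux}

Fix a sign. Write $\chi=\chi_\pm$ and $\nu=\mu_\pm+M^{1/2}H\le2M$. Since $M\nu\le M^{3/2}(\mu_\pm^{1/2}+H)$, H\"older's inequality and Lemmas \ref{lem:avg} and \ref{lem:leak} give
\begin{equation}\label{eq:errors}
\E_\pm(M\nu)\lesssim A^{-1/2},\qquad \E_\pm(Mh)\lesssim A^{-1},\qquad \E_\pm\big((M+h)^{4/3}P\big)\lesssim A^{-1/3}.
\end{equation}

Recall that $b=\rho\varpi+\rho\omega_3$ and that $\varpi>0$ on the band. Hence $(1-\chi)\av b$ and the negative part of $\chi\av b$ are both $O(\nu)$ in $L^1_y$. The same holds for the second tube. Together with $\int\av b\,dy=\Gamma$ and \eqref{eq:osc}, this shows
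\begin{equation}\label{eq:mainterm}
\Big|\int\Omega\,\chi\av b\,dy-\Gamma\Omega_\pm\Big|\le\Gamma d_0+C\nu,\qquad \Big|\int\wt\chi\av{\wt b}\,dy-\wt\Gamma\Big|\le C\nu .
\end{equation}

In case (b), $U_1$ is bounded and equals $\Omega(I)$ on the band. Therefore
\[
\av\cF=\int\Omega\,\chi\av b\,dy+O(\nu+M^{5/6}P),
\]
and \eqref{eq:key2} follows from \eqref{eq:errors} and \eqref{eq:mainterm}. It remains to treat case (a).

\medskip
\textbf{Step 1.} Reduction to the background velocity.
\smallskip

Since $K$ is odd, $\cF=\cQ(b,\wt b)+\int(\wt a\cdot j+a\cdot\wt j)\,dy$, where
\[
\cQ(b,\wt b)=\iint\kappa(y,y')\,b(y)\wt b(y')\,dy\,dy',\qquad \kappa=K(y-y')\cdot\big(U_h(y)-U_h(y')\big).
\]
As $U$ is Lipschitz, $|\kappa|\lesssim1$ and $|\nabla_{y'}\kappa|\lesssim|y-y'|^{-1}$. By Lemma \ref{lem:slab},
\begin{equation}\label{eq:s1}
|\av\cF-\av{\cQ(b,\wt b)}|\le\|\wt a\|_3\|j\|_{3/2}+\|a\|_3\|\wt j\|_{3/2}\lesssim(M+h)^{4/3}P .
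\end{equation}

\medskip
\textbf{Step 2.} Averaging and localizing the two factors.
\smallskip

On the slab, write $\wt b-\av{\wt b}=\dv\wt F$ as in Lemma \ref{lem:slab}(iii), and integrate by parts in $y'$. The Hardy-Littlewood-Sobolev inequality gives
\begin{align}
\big|\av{\cQ(b,\wt b)}-\cQ(\av b,\av{\wt b})\big|&\lesssim\lambda\iint\frac{\av{|b|}(y)\,\av{|\wt B_h|}(y')}{|y-y'|}\,dy\,dy'\nonumber\\
&\lesssim\lambda\|b\|_{4/3}\|\wt B_h\|_{4/3}\lesssim Mh .\label{eq:s2}
\end{align}
Since $\kappa$ is bounded and $\|b\|_1+\|\wt b\|_1\lesssim M$, we also have
\begin{equation}\label{eq:s3}
\big|\cQ(\av b,\av{\wt b})-\cQ(\chi\av b,\wt\chi\av{\wt b})\big|\lesssim M\nu .
\end{equation}

\medskip
\textbf{Step 3.} The mean rate of rotation.
\smallskip

Consider the product of annuli on which $-\frac14<I(y)<\frac34$ and $-\frac34<I(y')<-\frac14$. There the streamline of $y$ encloses $y'$, while that of $y'$ does not enclose $y$. Thus $\arg(y-y')-\theta(y)$ has zero increment along both generating loops, and it has a smooth real-valued branch $\Theta$. With $\mathcal D=U_h(y)\cdot\nabla_y+U_h(y')\cdot\nabla_{y'}$,
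\[
2\pi\kappa=\mathcal D\arg(y-y')=\Omega(I(y))+\mathcal D\Theta .
\]
Put $\Theta_*=\chi(y)\wt\chi(y')\Theta\in C_c^\infty(\R^4)$. The cutoffs are annihilated by $\mathcal D$, so
\begin{equation}\label{eq:s4}
2\pi\cQ(\chi\av b,\wt\chi\av{\wt b})=\int\Omega\,\chi\av b\,dy\int\wt\chi\av{\wt b}\,dy'+\iint(\mathcal D\Theta_*)\av b\av{\wt b}\,dy\,dy' .
\end{equation}
By \eqref{eq:mainterm}, the first term on the right differs from $2\pi\Gamma_*\Omega_\pm$ by at most $2\pi\Gamma_*d_0+CM\nu$.

The band is bounded and $H\le1$. So over the band, $\av b$ and $\av{\wt b}$ are $O(1)$ in $L^1_y$, while $\av j$ and $\av{\wt j}$ are $O(P)$ in $L^1_y$. The equation $\partial_t\av b+\dv_y(U_h\av b+\av j)=0$ and its analogue for $\wt b$ show that the last term of \eqref{eq:s4} equals
\[
\partial_t\iint\Theta_*\av b\av{\wt b}\,dy\,dy'+O(P),
\]
where the double integral is $O(1)$. Its average under $\E_\pm$ is therefore $O(T^{-1}+\E_\pm P)$, which is $O(A^{-1/3})$ because $T\ge A$.

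Combining \eqref{eq:s1}--\eqref{eq:s4} with \eqref{eq:errors}, we obtain \eqref{eq:key2}. This completes the proof of Proposition \ref{prop:key}.

\section{Monotone vortices}\label{sec:monotone}

Here we prove Theorem \ref{thm:sup}. Under its hypotheses, the angular velocity $\Omega(r)=r^{-2}\int_0^r\varpi(r')r'dr'$ satisfies $0<\varpi\le2\Omega\lesssim(1+r)^{-2}$, and $r\Omega'=\varpi-2\Omega<0$ for $r>0$. The background pressure is $-\int_r^\infty r'\Omega^2dr'$.

The helicity density $\hh=V\cdot W=U\cdot\omega+\varpi u_3+u\cdot\omega$ obeys
\begin{equation}\label{eq:hel}
(\partial_t+V\cdot\nabla)\hh=W\cdot\nabla L,\qquad L=\tfrac12|V|^2-\Pi=L_0+L_1,
\end{equation}
where
\[
L_0=\tfrac12r^2\Omega^2+\int_r^\infty r'\Omega^2\,dr',\qquad L_1=U\cdot u+\tfrac12|u|^2-p .
\]
We have $0<L_0\lesssim(1+r)^{-2}$. Moreover, $L_0'=r^2\Omega\Omega'$ is negative for $r>0$ and is $O((1+r)^{-3})$.

Let $T$ be large and $A\ge1$. In this section we use the parameters
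\[
E=1+\sup_{t\le T}\|u\|_{L^2},\quad \Lambda=1+\sup_{t\le T}\|\omega\|_{L^\infty},\quad \ell=\frac T{A\Lambda},\quad \delta=\Lambda E\Big(\frac{\log T}\ell\Big)^{1/2}.
\]
Since $\delta^2=A\Lambda^3E^2T^{-1}\log T$, it suffices to bound $\delta$ from below for one fixed $A$. We may assume that $A\delta\le1$. Then
\begin{equation}\label{eq:small}
\Lambda^2E^2\log T\le\delta\ell\le\ell\le T,\qquad \|u\|_{L^\infty}\lesssim E+\Lambda\lesssim T^{1/2}.
\end{equation}

\medskip
\textbf{Step 1.} Preliminary bounds.
\smallskip

In terms of Riesz transforms, $p=\sum_{i,k}R_iR_k(2U_iu_k+u_iu_k)$. The linear part is $O(E)$ in $L^2$. For $q=1+1/\log T$, the $L^q$ norm of the quadratic part is at most $C(q-1)^{-1}\|u\|_{L^{2q}}^2\lesssim E^2\log T$. If $|w|\lesssim1$ and $\|w\|_{L^2}^2\lesssim\ell$, then $\|w\|_{L^{q'}}\lesssim1$, and so
\begin{equation}\label{eq:L1}
\int_{\R^3}|wL_1|\,dx\lesssim\ell^{1/2}E+E^2\log T\lesssim\delta\ell .
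\end{equation}
We also have the crude bound $\|p\|_{L^2}+\|u\|_{L^4}^2\lesssim T$. The function $p_*=p+\frac12|u|^2$ solves $-\Delta p_*=\dv(2u\cdot\nabla U+\omega\times u)$, whence
\begin{equation}\label{eq:pstar}
\|\nabla p_*\|_{L^2}\lesssim\Lambda E .
\end{equation}

By \eqref{eq:sigma}, $\|\sigma\|_{L^2}\le TE=A\Lambda E\ell$. So the set $\{|\sigma|\ge\ell\}$ has measure at most $A^2\Lambda^2E^2\le\ell$. With $\cZ=\{|z|\le4\ell\}\cup\{|\sigma|\ge\ell\}$ and $R=T^{10}$, it follows that
\begin{equation}\label{eq:Z}
\|L_0\|_{L^2(\cZ)}\lesssim\ell^{1/2},\qquad \Lambda E\,\big\||U|+|u|\big\|_{L^2(\cZ\cap\{r\le2R\})}\lesssim\delta\ell .
\end{equation}

\medskip
\textbf{Step 2.} The virial identity.
\smallskip

Take $\psi\in C_c^\infty((-3,3))$ with values in $[0,1]$ and equal to $1$ on $[-2,2]$. Define
\[
\varphi(t,x)=\int_{s(t,x)}^z\psi(z'/\ell)\,dz' .
\]
Then $|\varphi|\le|\sigma|$. The functions $\varphi$, $\psi(z/\ell)$ and $\psi(s/\ell)$ vanish outside $\cZ$. Let $\qq=W\cdot\nabla s$, so that $\qq(t,X(t,\alpha))=\varpi(\alpha)+\omega_{0,3}(\alpha)$ by \eqref{eq:cauchy}. From \eqref{eq:hel},
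\begin{equation}\label{eq:virial}
\partial_t(\varphi\hh)+\dv\big(\varphi(V\hh-WL)\big)=\psi(z/\ell)(u_3\hh-W_3L)+\psi(s/\ell)\,\qq L .
\end{equation}
We multiply by $\zeta_R=\zeta(r/R)$, integrate over $\R^3$, and average over $0\le t\le T$.

Since $|\hh|\lesssim\Lambda(|U|+|u|)$, \eqref{eq:Z} gives $|\int\zeta_R\varphi\hh\,dx|\lesssim T\delta\ell$. Hence the time derivative contributes $O(\delta\ell)$. On $\{R\le r\le2R\}$ we have $|V\hh-WL|\lesssim\Lambda(R^{-2}+|u|^2+|p|)$. So the divergence contributes $O(R^{-1}\Lambda\cdot TE\cdot T)=O(1)$.

On the right side, we expand
\[
W_3L=\varpi L_0+\varpi L_1+\omega_3(U\cdot u+|u|^2)+\omega_3(L_0-p_*).
\]
The terms $u_3\hh$ and $\omega_3(U\cdot u+|u|^2)$ contribute $O(\delta\ell)$ by \eqref{eq:Z}. So do $\varpi L_1$ and $\qq L_1$, by \eqref{eq:L1}. In the term $\omega_3(L_0-p_*)$, we write $\omega_3=\partial_1u_2-\partial_2u_1$ and integrate by parts. By \eqref{eq:pstar}, the result is $O(\ell^{1/2}E+\Lambda E^2)=O(\delta\ell)$. The part of $\qq L_0$ that contains $\omega_{0,3}$ contributes $O(\ell^{1/2})$ by \eqref{eq:Z}. In the two remaining terms, $\zeta_R$ can be removed at a cost $O(\ell R^{-2})$.

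Writing $X=X(t,\alpha)$, we arrive at
\begin{equation}\label{eq:vir2}
\frac1T\int_0^T\!\!\int_{\R^3}\psi(\alpha_3/\ell)\,\varpi(\alpha)\big(L_0(\alpha)-L_0(X)\big)\,d\alpha\,dt=O(\delta\ell).
\end{equation}

\medskip
\textbf{Step 3.} Convexity.
\smallskip

Both $\varpi$ and $L_0$ decrease strictly to $0$ as functions of $r$. Hence there is a strictly convex $S\in C^1([0,L_0(0)])$ with $S(0)=0$ and $S'(L_0)=\varpi$. It satisfies $0\le S(L_0)\le\varpi L_0$. Set
\[
D=S(L_0(X))-S(L_0(\alpha))+\varpi(\alpha)\big(L_0(\alpha)-L_0(X)\big)\ge0 .
\]
By incompressibility,
\[
\int\psi(\alpha_3/\ell)\big(S(L_0(X))-S(L_0(\alpha))\big)\,d\alpha=\int\big(\psi(s/\ell)-\psi(z/\ell)\big)S(L_0)\,dx .
\]
The modulus of the right side is at most $C\ell^{-1}\|\sigma\|_{L^2}\|L_0\|_{L^2(\cZ)}\lesssim A\delta\ell$. Together with \eqref{eq:vir2}, this shows that the time average of $\int\psi(\alpha_3/\ell)D\,d\alpha$ is $O(A\delta\ell)$.

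By strict convexity and compactness, for every $\gamma>0$ there is $C_\gamma\geq1$ such that $|L_0(X)-L_0(\alpha)|\le\gamma+C_\gamma D$. Therefore
\begin{equation}\label{eq:stay}
\frac1{T\ell}\int_0^T\!\!\int_{|\alpha_3|\le2\ell}\rho_0(\alpha)\,|L_0(X)-L_0(\alpha)|\,d\alpha\,dt\lesssim\gamma+C_\gamma A\delta .
\end{equation}

\medskip
\textbf{Step 4.} The helicity of one tube.
\smallskip

By \eqref{eq:hel}, \eqref{eq:cauchy} and $\dv(\rho_0W_0)=0$,
\begin{equation}\label{eq:tube}
\frac d{dt}\int\rho_0\,\zeta(\alpha_3/\ell)\,\hh(t,X)\,d\alpha=-\frac1\ell\int\rho_0W_{0,3}\,\zeta'(\alpha_3/\ell)\,L(t,X)\,d\alpha .
\end{equation}
The integral on the left is $O(\Lambda\ell+\Lambda\ell^{1/2}E)=O(T/A)$. We average \eqref{eq:tube} in time and replace $L(t,X)$ by $L_0(\alpha)$, using \eqref{eq:L1} and \eqref{eq:stay}. This gives
\begin{equation}\label{eq:final}
\Big|\frac1\ell\int\rho_0W_{0,3}\,\zeta'(\alpha_3/\ell)\,L_0(\alpha)\,d\alpha\Big|\lesssim A^{-1}+\gamma+C_\gamma A\delta .
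\end{equation}

By \eqref{eq:small}, $\ell\ge\log T\ge z_0$. So, by \eqref{eq:ends}, the left side of \eqref{eq:final} is $\Gamma$ times the distance between an average of $L_0$ over $\supp\chi_+$ and an average of $L_0$ over $\supp\chi_-$. By \eqref{eq:osc}, these supports lie in disjoint compact intervals of radii. As $L_0$ is strictly monotone, the left side is at least a positive constant independent of $A$, $\gamma$ and $T$.

Fixing $A$ large and $\gamma$ small, we conclude that $\delta$ is bounded below independently of $T$. This proves Theorem \ref{thm:sup}.

\appendix
\section{Appendix: density of the unstable set}

\begin{proof}[Proof of Lemma \ref{lem:dense}]
We may assume that $u_0\notin\cO$. The function $I_+(\cdot,1)$ is continuous on the connected set $\{\frac18<I<\frac38\}$, and it differs from $I$ by at most $\frac1{100}$. So it is not constant, and there is a point $y^1$ in this set near which it is not locally constant. Let $y(z)$ be the solution of \eqref{eq:ode} with $y(1)=y^1$, and put $y^0=y(0)$. Then $0<I(y^0)<\frac12$. Since $u_0\notin\cO$, we have $I_-(y^0,0)=I_+(y^1,1)$.

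Let $v$ be a small divergence free field in $C_c^\infty(\Sigma)$, where $\Sigma=\R^2\times(0,1)$. Replacing $u_0$ by $u_0+v$ changes neither $I_-(\cdot,0)$ nor $I_+(\cdot,1)$. Let $Y(v)\in\R^2$ be the position at height $1$ of the new vortex line issued from $(y^0,0)$. The linearization of \eqref{eq:ode} gives
\[
Y'(0)v=\int_0^1\frac{\mathcal R(z)}{W_{0,3}}\Big((\curl v)_h-y'(z)(\curl v)_3\Big)\,dz .
\]
Here $\mathcal R(z)$ is an invertible $2\times2$ matrix, and the fields are evaluated at $(y(z),z)$.

We claim that $Y'(0)$ is onto. If not, we pair this formula with a nonzero vector orthogonal to its range. This produces a nonzero vector measure $\mathfrak m$, carried by the arc $\{(y(z),z)\}$, which annihilates $\curl\curl\xi$ for every $\xi\in C_c^\infty(\Sigma;\R^3)$. The distribution $\curl\mathfrak m$ is then curl free and divergence free in $\Sigma$, hence harmonic. It is supported on the arc, so it vanishes. Thus $\mathfrak m=\nabla\phi$ for some $\phi\in BV_{\mathrm{loc}}(\Sigma)$. The complement of the arc in $\Sigma$ is connected and has full measure, so $\phi$ is constant. This contradicts $\mathfrak m\neq0$.

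By the inverse function theorem, $Y$ is a local diffeomorphism at $0$ on some two-dimensional space of such fields $v$. By the choice of $y^1$, this space contains a sequence $v_j\to0$ with
\[
I_+(Y(v_j),1)\ne I_+(y^1,1)=I_-(y^0,0).
\]
Hence $u_0+v_j\in\cO$ for all large $j$.
\end{proof}

\end{document}
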